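\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\items}{\mathcal{M}}
\newcommand{\MMS}{\mathrm{MMS}}
\newcommand{\unit}{\mathbf{e}}

\title{Nearly Tight Ordinal Maximin Share Approximations for Chores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider ordinal approximations of the maximin share (MMS) when indivisible chores are divided among $n$ agents with additive costs. Allocations that are 1-out-of-$d$ MMS were known to exist for $d=\lfloor\frac{9}{11}n\rfloor$ and, more recently, for $d=n-\tilde O(n^{2/3})$, while $d=n-1$ had not been ruled out. We prove that
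\begin{itemize}
\item 1-out-of-$(n-O(\log^2 n))$ MMS allocations always exist and can be computed in polynomial time.
\item 1-out-of-$(n-c\log n)$ MMS allocations need not exist, for a constant $c>0$. For goods, the same construction rules out 1-out-of-$(n+c\log n)$ MMS. This gives a negative answer to the 1-out-of-$(n+1)$ question that goes back to Budish (2011).
\item The optimal guarantee is $d=n-\Theta(\log n)$ when every chore costs at least a fixed small fraction of the share.
\end{itemize}
For unrestricted costs, our two bounds on $n-d$ differ by a factor of $\log n$.
\end{abstract}

\section{Introduction}
A set $\items$ of $m$ indivisible chores has to be divided among $n$ agents. Agent $i$ has an additive cost function $v_i$, so a bundle $S$ costs her $v_i(S)=\sum_{c\in S}v_i(c)$. The maximin share (MMS) of Budish~\cite{Budish} measures fairness against what an agent could secure by cutting the chores into bundles herself and choosing last. Writing $\Pi_d(\items)$ for the partitions of $\items$ into $d$ bundles, let
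\[
\MMS_i^d(\items):=\min_{(S_1,\dots,S_d)\in\Pi_d(\items)}\ \max_j v_i(S_j),
\qquad \mu_i:=\MMS_i^n(\items).
\]
An MMS allocation gives every agent $i$ a bundle of cost at most $\mu_i$. Such an allocation can fail to exist already for three agents~\cite{Aziz,FST}, and two relaxations have received most of the attention.

\paragraph{$\alpha$-MMS} Here agent $i$ may be charged up to $\alpha\mu_i$. The factor $13/11$ is attainable for every $n$~\cite{HS}. The optimal factor tends to $1$ as $n$ grows~\cite{LLTWZ}, but it is at least $1+\Omega(1/\log n)$~\cite{FGlower}, which strengthens an earlier bound in~\cite{EGlower}.

\paragraph{$1$-out-of-$d$-MMS} Here agent $i$ may be charged up to $\MMS_i^d(\items)$ for some $d<n$. Hosseini, Searns and Segal-Halevi~\cite{HSS} obtained $d=\lfloor\frac34n\rfloor$. Garg, Huang and Segal-Halevi~\cite{GHS} raised this to $d=\lfloor\frac9{11}n\rfloor$ by analyzing a heterogeneous version of First Fit Decreasing. The best bound we are aware of is $d=n-\tilde O(n^{2/3})$, due to Lin, Wu and Zhou~\cite{LWZ}, who also guarantee ex-ante proportionality. To our knowledge, no value $d<n$ was known to be impossible.

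\subsection{Our contributions}
We show that the optimal value of $n-d$ lies between $\Omega(\log n)$ and $O(\log^2n)$.
\begin{itemize}
\item {\bf 1-out-of-$(n-4\lceil\log_2n\rceil^2)$ MMS allocations exist} in all additive instances (Theorem~\ref{thm:upper}). With a larger constant they can be found in polynomial time. The bound improves on~\cite{LWZ} asymptotically, and on $\frac9{11}n$ for all $n\ge3200$.
\item {\bf 1-out-of-$(n-c\log n)$ MMS allocations need not exist} (Theorem~\ref{thm:lower}). In particular, neither $n-1$ nor $n-k$ for any constant $k$ can be guaranteed. The construction also excludes 1-out-of-$(n+c\log n)$ MMS for goods, and shows that exact MMS can require discarding $\Omega(\log n)$ chores.
\item {\bf The answer is $n-\Theta(\log n)$ in the absence of tiny chores} (Corollary~\ref{cor:tight}), that is, when $v_i(c)\ge\delta\mu_i$ for all $i,c$ and a fixed $\delta\le1/100$.
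\end{itemize}
We do not determine the exact order of $n-d$ for unrestricted costs. Our constant $c$ is very small, so the lower bound says nothing about small $n$.

The upper bound uses the geometric grouping and repeated halving of Karmarkar and Karp~\cite{KK}, which Feige and Grinberg~\cite{FG} have already employed for the ordinal MMS of goods. The additional difficulty for chores is that whatever the rounding leaves uncovered must be done by somebody, and the agents disagree on which chores are small. We resolve it by setting aside, for each scale of costs, the agents who reach that scale first. The smallest chores are rounded as in Lenstra, Shmoys and Tardos~\cite{LST}.

The lower bound is the main new construction. As in~\cite{KPW,FST}, all agents use small perturbations of one common weight. The obstruction is that rounding errors add up along a path in a binary tree. This is the familiar discrepancy argument for the Haar basis (see, e.g.,~\cite{Kunisky}), and it is close in spirit to the three permutations of Newman, Neiman and Nikolov~\cite{NNN}. The work lies in forcing such errors although every agent has a perfect partition of her own. For this we use sums of squares, as in Behrend's construction~\cite{Behrend}, in a gadget that resembles a locally decodable code~\cite{KT}.

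\subsection{Further related work}
The paper~\cite{GHS} also treats factored and personalized bivalued instances. Exact MMS allocations for the latter were subsequently obtained by Zhang~\cite{Zhang}. Another relaxation leaves some chores unallocated. Discarding $n-3$ chores suffices for exact MMS when $n\ge4$~\cite{MaWu}, and so does discarding $\tilde O(n^{3/4})$ chores~\cite{LWZ}.

In ordinary bin packing, the additive gap of the configuration LP is $O(\log \mathrm{OPT})$~\cite{HR}. Its connection to permutation discrepancy was found in~\cite{EPR}. The gap was recently shown to be unbounded~\cite{OpenAI}, and to be $\Omega(\log^*\mathrm{OPT})$ with three items per bin~\cite{DoronArad}. Our lower bound relies on agents having different costs. It neither uses nor improves these results.

\paragraph{Goods} For goods, the share is the largest value that all $d$ bundles of a partition can reach, and the relaxation takes $d>n$. Budish~\cite{Budish} achieved $d=n+1$ at the price of a small error in the supply of goods. Whether $d=n+1$ is achievable exactly for additive valuations has remained open; see~\cite{FG}. Ezra and Garbuz~\cite{EG} obtained $d=n+O(\sqrt{n\log n})$, and Feige and Grinberg~\cite{FG} obtained $d=n+O(\log^2n)$. Their rounding is also used in the work~\cite{LLTWZ} on multiplicative approximation. Theorem~\ref{thm:lower} shows that their bound is optimal up to a factor of $O(\log n)$ in the additive term.

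\section{Preliminaries}
Let $[t]=\{1,\dots,t\}$. Logarithms are to base $2$, and all costs are positive.

\paragraph{IDO instances} An instance has identical order preferences (IDO) if the chores can be numbered $1,\dots,m$ so that every agent's costs are nonincreasing. Sorting each agent's costs separately produces an IDO instance with the same shares. Any allocation for it can be converted, in polynomial time, into an allocation for the original instance in which nobody pays more~\cite{HL}. We therefore assume IDO in Section~\ref{sec:upper}.

\paragraph{Vertices} If a polytope is defined by nonnegativity of the variables and $r$ further linear equations or inequalities, then each of its vertices has at most $r$ positive coordinates.

\paragraph{Karmarkar--Karp algorithm} There are a constant $\gamma_0$ and a polynomial-time algorithm that packs every bin packing instance into at most $\mathrm{OPT}+\gamma_0\log^2(\mathrm{OPT}+1)$ bins~\cite{KK}. We use this only for the claim about running time.

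\section{1-out-of-$(n-O(\log^2 n))$ MMS}\label{sec:upper}
Throughout this section, $n\ge2$ and $L:=\lceil\log n\rceil$.

\begin{lemma}\label{lem:round}
Let $d\ge1$ and $K\ge0$ be integers with $n\ge d+4L(K+1)$. Suppose each agent $i$ is given a threshold $\tau_i$ and a partition of $\items$ into $d$ bundles of cost at most $\tau_i$. Suppose also that either $2^{K+1}\ge n$, or $v_i(c)>2^{-K}\tau_i$ for all $i,c$. Then an allocation in which every agent $i$ pays at most $\tau_i$ exists and can be computed in polynomial time.
\end{lemma}
\begin{proof}
Scale the costs so that every $\tau_i=1$.

\emph{Helpers.} Let $t_i(\ell)$ be the number of chores that cost agent $i$ more than $2^{-\ell}$. For $\ell=0,\dots,K$ in turn, let $H_\ell$ consist of the $4L$ agents with the smallest $t_i(\ell)$ among those not yet chosen. Call $d$ of the remaining agents the \emph{main} agents. Any others receive nothing.

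Let $T_\ell$ be the minimum of $t_i(\ell)$ over the main agents, and let $T_{K+1}:=m$. Then $0=T_0\le T_1\le\dots\le T_{K+1}$. Put $\items_\ell:=\{T_\ell+1,\dots,T_{\ell+1}\}$. An agent in $H_\ell$ has $t_i(\ell)\le T_\ell$, so she can take any $2^\ell$ chores of $\items_\ell$. For $\ell<K$, each chore of $\items_\ell$ costs each main agent more than $2^{-\ell-1}$. Hence every bundle $B$ in the partition of a main agent satisfies
\begin{equation}\label{eq:size}
\sum_{\ell<K}2^{-\ell}\,|B\cap\items_\ell|<2 .
\end{equation}

\emph{Rounding.} Each main agent $i$ maintains a probability distribution $(x_{i,B})_B$ on the $d$ bundles of her partition, initially uniform. So every chore is initially covered with total weight $1$. If $\items_K\ne\emptyset$, put
\[
\sigma_{i,B}:=\frac{v_i(B\cap\items_K)}{v_i(\items_K)},\qquad \Phi(x):=\sum_{i,B}\sigma_{i,B}\,x_{i,B},
\]
so that initially $\Phi(x)=1$. If $\items_K=\emptyset$, put $\Phi:=0$.

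In one round, let $F\neq\emptyset$ be the set of main agents whose distribution is not concentrated on one bundle. Only their distributions will change. For $\ell<K$ and $c\in\items_\ell$, define
\[
P_x(c):=\sum_{i\in F}\sum_Bx_{i,B}\,\bigl|B\cap\{T_\ell+1,\dots,c\}\bigr| .
\]
For every positive multiple $b$ of $4\cdot2^\ell$ that $P_x$ reaches on $\items_\ell$, take the first $c\in\items_\ell$ with $P_x(c)\ge b$ and impose the constraint $P_y(c)\ge b$ on the new distributions $y$. By~\eqref{eq:size}, there are fewer than $2|F|/4$ such constraints in total. They are satisfied by $x$. Replace $x$ by a vertex $y$ of the resulting polytope that maximizes $\Phi$.

The agents of $F$ now have fewer than $|F|+|F|/2$ positive variables, so fewer than $|F|/2$ of them have more than one. Moreover, $\Phi$ has not decreased. Since $P_y$ is nondecreasing on $\items_\ell$, we also have $P_y(c)>P_x(c)-4\cdot2^\ell$ for all $c\in\items_\ell$.

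After at most $L$ rounds, each main agent $i$ is left with a single bundle $B_i$, and
\begin{equation}\label{eq:prefix}
\sum_i\bigl|B_i\cap\{T_\ell+1,\dots,c\}\bigr|\ \ge\ c-T_\ell-4L\,2^\ell
\qquad(\ell<K,\ c\in\items_\ell).
\end{equation}

\emph{Allocating $\items_\ell$ for $\ell<K$.} Give the first $4L\,2^\ell$ chores of $\items_\ell$ to $H_\ell$, or all of them if there are fewer. Sort the pairs $(i,c)$ with $c\in B_i\cap\items_\ell$ by $c$, and give the $j$-th remaining chore to the agent in the $j$-th pair. By~\eqref{eq:prefix}, this pair exists and its chore is no later in the order than the one assigned. Thus main agent $i$ pays at most $v_i(B_i\cap\items_\ell)$.

\emph{Allocating $\items_K$.} Suppose $\items_K\ne\emptyset$. Then the first alternative of the lemma holds, so $2^{K+1}\ge n$. We have $\sum_i\sigma_{i,B_i}\ge1$. Splitting every chore of $\items_K$ in proportion to the numbers $\sigma_{i,B_i}$ therefore gives a solution of
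\[
y\ge0,\qquad \sum_iy_{ic}=1\quad(c\in\items_K),\qquad
\sum_{c\in\items_K}v_i(c)y_{ic}\le v_i(B_i\cap\items_K)\quad(i\text{ main}).
\]
A vertex of this polytope has at most $|\items_K|+d$ positive coordinates, so it splits at most $d$ chores. Give these to $H_K$, which has room for $4L\,2^K\ge d$ chores. Assign the others as the vertex does.

Main agent $i$ pays at most $v_i(B_i)\le1$ in total. The procedure solves at most $L+1$ linear programs of polynomial size.
\end{proof}

\begin{theorem}\label{thm:upper}
Consider $n$ agents with additive costs.
\begin{enumerate}
\item[(a)] If $n>4L^2$, a 1-out-of-$(n-4L^2)$ MMS allocation exists.
\item[(b)] Let $0<\delta\le1$ and $k:=4L(\lfloor\log(1/\delta)\rfloor+3)$. If $n\ge2k$ and $v_i(c)\ge\delta\mu_i$ for all $i,c$, a 1-out-of-$(n-k)$ MMS allocation exists.
\item[(c)] For integer costs, a 1-out-of-$(n-O(\log^2n))$ MMS allocation can be computed in polynomial time.
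\end{enumerate}
\end{theorem}
\begin{proof}
For (a), apply Lemma~\ref{lem:round} with $K=L-1$, $d=n-4L^2$ and $\tau_i=\MMS_i^d(\items)$.

For (b), let $d=n-k\ge n/2$. Merging bundles in pairs shows that $\tau_i:=\MMS_i^d(\items)\le2\mu_i$. So the lemma applies with $K=\lfloor\log(1/\delta)\rfloor+2$.

For (c), let $d'=n-4L^2$ and $d=d'-\lceil\gamma_0\log^2(n+1)\rceil$, and assume $d\ge1$. For agent $i$, call an integer capacity successful if every chore fits in a bin and the Karmarkar--Karp algorithm uses at most $d'$ bins. The capacity $0$ is unsuccessful, and every capacity that is at least $\MMS_i^d(\items)$ is successful. Binary search finds a successful $\tau_i$ such that $\tau_i-1$ is unsuccessful. Then $\tau_i\le\MMS_i^d(\items)$. Apply the lemma with $K=L-1$ to the resulting partitions into $d'$ bundles.
\end{proof}

\section{Reduction: Chores \& Goods}\label{sec:reduction}
All our impossibility results follow from one statement about covering items by bundles of a fixed weight. We extend functions on items additively to bundles.

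\begin{lemma}[Covering Lemma]\label{lem:cover}
There is an integer $C$ such that, for every sufficiently large $d$, there are an integer $h=\Theta(\log d)$, a set $\items$ of at most $13d$ items, integer weights $w:\items\to[C/60,C]$, and functions $g_1,\dots,g_h:\items\to\mathbb R$ with the following properties. Call a bundle $B$ \emph{valid for type $t$} if $w(B)=C$ and $g_t(B)\le0$.
\begin{enumerate}
\item[(i)] For every $t\in[h]$, the set $\items$ can be partitioned into $d$ bundles valid for type $t$.
\item[(ii)] Consider disjoint bundles, each assigned a type for which it is valid, with each type assigned at most $1.1d/h$ times. Then at least $h/20$ items are uncovered.
\end{enumerate}
\end{lemma}
The proof is in Section~\ref{sec:hard}. We first derive its consequences.

\begin{theorem}\label{thm:lower}
There is $c>0$ such that, for all sufficiently large $n$ and $k:=\lfloor c\log n\rfloor$, there are additive instances with $n$ agents and $O(n)$ items of each of the following kinds.
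\begin{enumerate}
\item[(a)] An instance of chores with no 1-out-of-$(n-k)$ MMS allocation, in which every chore costs every agent $i$ at least $\mu_i/100$.
\item[(b)] An instance of chores in which the agents cannot all receive cost at most $\mu_i$, even if any $k$ chores may be left unallocated.
\item[(c)] An instance of goods with no 1-out-of-$(n+k)$ MMS allocation, and hence with no 1-out-of-$(n+1)$ MMS allocation.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:cover} with $d=n-k$, $d=n$ and $d=n+k$, respectively. By (i), $w(\items)=dC$. Rescale each $g_t$ so that its absolute values sum to less than $1/2$. Divide the agents evenly among the $h$ types, so that each type has at most $\lceil n/h\rceil\le1.1d/h$ agents. An agent of type $t$ has cost function $w+g_t$ in (a) and (b), and valuation $w-g_t$ in (c).

By (i), every 1-out-of-$d$ share is at most $C$ for chores and at least $C$ for goods. In (a), this gives $\mu_i\le C$, while every chore costs at least $C/60-1/2\ge C/100$.

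Suppose an allocation of the excluded kind exists. Since weights are integers, all its bundles have weight at most $C$ in (a) and (b), and at least $C$ in (c). In each case the differences $|w(B)-C|$ sum to at most $kC$. So at least $n-kC\ge d-2kC$ bundles have weight exactly $C$, and each of them is valid for its owner's type. The items outside these bundles weigh at most $2kC^2$ in total, so there are at most $2kC^2$ of them. For small enough $c$ this is less than $h/20$, contradicting (ii).
\end{proof}

Theorems~\ref{thm:upper}(b) and~\ref{thm:lower}(a) give matching bounds.

\begin{corollary}\label{cor:tight}
Fix $0<\delta\le1/100$, and consider the instances with $n$ agents in which every chore costs every agent $i$ at least $\delta\mu_i$. The largest $d$ for which all of them have a 1-out-of-$d$ MMS allocation is $n-\Theta(\log n)$.
\end{corollary}

\section{Hard Instance}\label{sec:hard}
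In this section we prove Lemma~\ref{lem:cover}. The types correspond to the $h$ levels of a binary tree. The partition of type $t$ contains $q$ \emph{tree bundles} for every node of level $t$. Many \emph{shift bundles} absorb the items around them. Each shift bundle contains a token, and the unused tokens go to a cycle of \emph{stations}. The stations force any nearly complete cover to use the same mixture $\lambda$ of types everywhere. A node of level $t$ should then be used $q\lambda_t\le1/2$ times. It is used an integral number of times, and the errors add up along some root-to-leaf path.

\subsection{Items and shapes}
Let $\gamma$ be a large absolute constant, and let $h$ be the largest multiple of $6$ with $2^{\gamma h}\le d$. Put
\[
q:=h/6,\qquad N:=2^h,\qquad D:=qN,\qquad I:=6ND .
\]
Let $R$ be the largest multiple of $3^{h-1}$ such that $d_0:=(2I+3N)R+D\le d$, and let $R':=R/3^{h-1}$. The constants hidden in $O(\cdot)$ below do not depend on $\gamma$. We have $R\ge2^{\gamma h-O(h)}$, and $d\le2.2IR$ when $\gamma$ and $d$ are large. Call a quantity \emph{negligible} if its absolute value is at most $2^{O(h)}/R$. We fix $\gamma$ so large that all negligible terms below are smaller than $1/(2h)$.

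The items are as follows, where $j\in\{1,2,3\}$.
\begin{itemize}
\item The class $X_j$ has one item at each \emph{position} in $[NR+D]$. The class $Y_j$ has one item at each position in $[NR]$.
\item The class $U_j$ has $R$ \emph{tokens} in each \emph{cell} $(p,\beta)\in[N]\times\{-D,\dots,D\}$. Cells are ordered lexicographically.
\item There are $I$ stations, numbered $1,\dots,I$ cyclically and divided into three groups of size $2ND$. Each station has $R$ \emph{inner keys}, $R$ \emph{outer keys} and two \emph{layers}. Each layer has $R'$ \emph{centers} and $2R'$ \emph{ends} at every point of $\{-1,0,1\}^h$.
\item There are $d-d_0$ \emph{fillers}.
\end{itemize}
The items of $Y_1,X_2,Y_3$, the keys and the fillers are called \emph{leaders}. There are exactly $d$ of them. All other items are \emph{followers}. We consider bundles of the following \emph{shapes}, each containing one leader and at most $12$ followers.
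\begin{center}
\begin{tabular}{ll}
\hline
Shape & Contents\\
\hline
tree & one item from each of $X_1,X_2,X_3$\\
$j$-shift & one item from each of $X_j,Y_j,U_j$\\
inner & an inner key of group $j$, a token of $U_j$, one center and two ends per layer\\
outer & an outer key, two centers and four ends per layer\\
filler & one filler\\
\hline
\end{tabular}
\end{center}
The shape prescribes the layer, $1$ or $2$, of each center and end, but not its station.

\begin{claim}\label{claim:shapes}
For $C=10^{22}+1$ there are integer weights in $[C/60,C]$ such that $w(B)=C$ if and only if $B$ has one of these shapes.
\end{claim}
\begin{proof}
There are ten classes of followers: $X_1,X_3,Y_2,U_1,U_2,U_3$, and the centers and the ends of each of the two layers. Give the nine classes other than $Y_2$ the codes $\alpha=100^0,\dots,100^8$, and put $\alpha(Y_2):=\alpha(X_1)+\alpha(X_3)-\alpha(U_2)$. A follower weighs $2(10^{20}+\alpha)$. A leader weighs $C$ minus the weight of the followers in its shape. The two shapes led by $X_2$ give the same value.

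Followers have even weight, and leaders have odd weight greater than $C/2$. So a bundle of weight $C$ has exactly one leader, and its followers weigh the same as those in that leader's shape. Since $|\alpha|\le2\cdot10^{16}$, the number of followers is also the same, and hence so is the sum of their codes. Expand $\alpha(Y_2)$ in both sums. The coefficients of each power of $100$ differ by less than $100$, so they are equal. Therefore the two multisets of classes differ only by exchanging $\{X_1,X_3\}$ with $\{Y_2,U_2\}$. This is possible only for a leader in $X_2$, where it exchanges the tree shape with the $2$-shift shape.
\end{proof}

\subsection{Canonical partitions}
The elements of $[N]$ are called \emph{leaves}. For $t\in[h]$, the \emph{nodes} of level $t$ are the triples
\[
a=(a_1,a_2,a_3)=\frac N{2^t}\,(2b,\ 2b+1,\ 2b+2),\qquad 0\le b<2^{t-1}.
\]
The node $a$ contains the leaves $p$ with $a_1<p\le a_3$. Its \emph{Haar function} is
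\[
H_a(p):=\mathbf1[a_1<p]-2\cdot\mathbf1[a_2<p]+\mathbf1[a_3<p],
\]
which is $1$ on the left half of the node, $-1$ on the right half, and $0$ elsewhere.

Fix a type $t$. Its \emph{canonical partition} consists of the fillers as singletons and the following bundles.

\paragraph{Tree bundles} For each node $a$ of level $t$ and each $b\in[q]$, take the items at position $a_jR+b$ of $X_j$ for $j=1,2,3$. In addition, for each of the last $D-q2^{t-1}$ positions, take the items at that position in $X_1,X_2,X_3$. We call the latter \emph{padding} bundles. This gives $D$ tree bundles, which can be listed so that all three positions increase. We call the items they use \emph{reserved}.

\paragraph{Shift bundles} For each leaf $p$, let $\beta_j(p)$ be $q$ times the number of level-$t$ nodes with $a_j<p$, taken with a minus sign for $j=1,3$ and a plus sign for $j=2$. For each $j$ and each $y\in[NR]$, take the item at position $y$ of $Y_j$, the $y$-th unreserved item of $X_j$, and a token of $U_j$ from the cell $(p,\beta_j(p))$, where $p=\lceil y/R\rceil$. The two positions in such a bundle differ by at most $D$.

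Call a leader in $Y_1$, $X_2$ or $Y_3$ \emph{marginal} if its position is within $2D$ of a multiple of $R$. There are $O(ND)$ marginal leaders. Every reserved position is within $D$ of a multiple of $R$, so counting the reserved positions that have been skipped gives the following fact.
\begin{equation}\label{eq:shift}
\parbox{0.85\textwidth}{A non-marginal leader at position $x$, with $p=\lceil x/R\rceil$, leads a canonical $j$-shift bundle. Its followers are at position $x-\beta_j(p)$ and in cell $(p,\beta_j(p))$.}
\end{equation}

\begin{example}
For $t=1$ the only node is $(0,N/2,N)$. Hence $\beta_1(p)=-q$ and $\beta_3(p)=0$ for all $p$, while $\beta_2(p)$ is $0$ for $p\le N/2$ and $q$ afterwards.
\end{example}

\paragraph{Inner and outer bundles} The shift bundles use up $N$ cells of $U_j$. Match the other $2ND$ cells to the stations of group $j$, and let $\theta_t(i)$ be the cell matched to station $i$. Let $\unit_t$ be the $t$-th unit vector. For each station $i$ and each $\xi\in\{-1,0,1\}^h$ with $\xi_t=0$, form the following.
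\begin{itemize}
\item $R'$ inner bundles. Each has an inner key of station $i$ and a token from $\theta_t(i)$. From each layer of station $i$ it takes a center at $\xi$ and ends at $\xi+\unit_t$ and $\xi-\unit_t$.
\item $R'$ outer bundles. Each has an outer key of station $i$. From layer $1$ of station $i$, and likewise from layer $2$ of station $i+1$, it takes centers at $\xi+\unit_t,\ \xi-\unit_t$ and ends at $\xi+\unit_t,\ \xi-\unit_t,\ \xi,\ \xi$.
\end{itemize}
Every item has now been used exactly once. So the canonical partition has $d$ bundles of weight $C$, and $|\items|\le13d$.

\subsection{Perturbations}
The function $g_t$ combines three functions $f,s_t,r_t$, in decreasing order of priority.

\paragraph{The function $f$} For a set $S$ of centers and ends, define two vectors in $\mathbb Z^h$ by summing over their points, with squares taken coordinatewise:
\[
A(S):=\sum_{\text{ends}}\xi-2\sum_{\text{centers}}\xi,\qquad
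Q(S):=\sum_{\text{ends}}\xi^2-2\sum_{\text{centers}}\xi^2 .
\]

\begin{definition}[Regular bundle]
Let $B$ be an inner or outer bundle whose key belongs to station $i$, and let $B^1,B^2$ be its parts in the two layers. We call $B$ \emph{regular} if
\begin{enumerate}
\item $A(B^1)=0$ and $Q(B^1)=Q(B^2)$;
\item the coordinates of $Q(B^1)$ sum to $2$ if $B$ is inner, and to $-2$ if $B$ is outer;
\item $B^1$ lies in station $i$, and $B^2$ lies in station $i$ if $B$ is inner and in station $i+1$ if $B$ is outer.
\end{enumerate}
\end{definition}
The canonical inner and outer bundles of type $t$ are regular, with $Q(B^1)=2\unit_t$ and $Q(B^1)=-2\unit_t$, respectively. It follows that each layer of each station has total $Q$ equal to $0$.

\begin{claim}\label{claim:f}
There is an integer function $f$ on items, with $|f|\le2^{O(h)}$ and vanishing outside the stations, such that an inner or outer bundle $B$ is regular if and only if $f(B)=0$.
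\end{claim}
\begin{proof}
Numbers $i_1,\dots,i_b$ all equal $i$ if and only if their sum is $bi$ and the sum of their squares is $bi^2$. So condition 3 amounts to four additive equations, and regularity amounts to $2h+5$ additive equations. Their right-hand sides depend only on the key, and we subtract them from the key's contribution. Each equation then says that a sum of integer labels over $B$ is zero.

The labels are $O(1)$ in the $2h$ equations of condition 1, and $O(I^2)$ in the other five. A bundle has at most $13$ items. Use the labels as the digits of one integer, with each radix larger than the absolute value of any possible digit sum. The product of the radices is $2^{O(h)}$.
\end{proof}

\paragraph{The function $s_t$} Let $s_t$ be $2$ on inner keys, $-2$ on outer keys, $-Q(\{c\})_t$ on each item $c$ of a first layer, and $0$ elsewhere. It vanishes on all canonical bundles of type $t$.

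\paragraph{The function $r_t$} Let $B$ be a tree or shift bundle. Its \emph{model} $B^*$ for type $t$ is the first canonical bundle of the same shape whose leader is at the position of $B$'s leader or later, if there is one.

\begin{claim}\label{claim:ranks}
There is a function $r_t$ on items, vanishing on centers, ends, outer keys and fillers, with the following properties.
\begin{enumerate}
\item[(a)] A tree or shift bundle $B$ has $r_t(B)\le0$ if and only if $B^*$ exists and each follower of $B$ is at the same position (or cell) as its counterpart in $B^*$, or later.
\item[(b)] An inner bundle with a key of station $i$ has $r_t(B)\le0$ if and only if its token is in cell $\theta_t(i)$ or later.
\end{enumerate}
\end{claim}
\begin{proof}
Conditions (a) and (b) give each leader a \emph{requirement} in each relevant follower class: the earliest permitted position or cell, or $\infty$ if there is no model. In (a), requirements are nondecreasing in the leader's position. We assign real ranks so that a follower meets a leader's requirement exactly when its rank is at least the leader's.

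Suppose a class of leaders already has strictly increasing ranks. The leaders whose requirement is met by a given follower form an initial segment, and this segment grows with the follower's position or cell. Rank the follower above this segment and below the other leaders. This can be done with ranks that strictly increase along the follower class, tokens in the same cell sharing a rank.

Start by giving rank $x$ to position $x$ of $X_2$, and apply this step to $X_1,X_3,Y_2$ and $U_2$. For $j=1,3$, give each leader in $Y_j$ the rank of its canonical follower in $X_j$, and apply the step to $U_j$. Finally, give the inner keys of station $i$ the rank of the cell $\theta_t(i)$. No item has been ranked twice.

Replace the ranks by integers $\rho$ in the same order, keeping ties. Put $r_t:=3^{-\rho}$ on ranked followers and $r_t:=-2\cdot3^{-\rho}$ on ranked leaders. A bundle has at most two ranked followers. So $r_t(B)\le0$ exactly when none of them has a smaller rank than the leader.
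\end{proof}

Now let
\[
g_t:=f+\varepsilon s_t+\varepsilon^2r_t .
\]
Since $f$ and $s_t$ are integer-valued, we can choose $\varepsilon>0$ so that $g_t(B)\le0$ if and only if $(f(B),s_t(B),r_t(B))$ is lexicographically at most $(0,0,0)$. Every canonical bundle of type $t$ has $f=s_t=0$ and $r_t\le0$. This proves part (i) of Lemma~\ref{lem:cover}.

\subsection{Lower bound}
Consider a family of bundles as in part (ii), and call its bundles \emph{members}. Suppose for contradiction that it leaves $u<h/20$ items uncovered. On tree and shift members, $f$ and $s_t$ vanish, so Claim~\ref{claim:ranks}(a) applies with the member's type.

We have $f(\items)=0$, and every member has $f\le0$. Thus at most $u\max|f|$ members have $f\ne0$. Consequently there is $E=2^{O(h)}$ such that all but at most $E$ of the keys, centers and ends lie in regular members. Let $\nu_{i,t}$ be the number of regular inner members that have type $t$ and a key of station $i$.

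\begin{claim}\label{claim:mixture}
Each member counted by $\nu_{i,t}$ has its token in cell $\theta_t(i)$ or later. Moreover, there is a probability vector $\lambda$ on $[h]$ such that, for all $i,t$,
\[
|\nu_{i,t}-\lambda_tR|\le2^{O(h)}\qquad\text{and}\qquad q\lambda_t\le1/2 .
\]
\end{claim}
\begin{proof}
Let $B$ be a regular inner member of type $t$. Since $A(B^1)=0$, its first layer consists of a center $\xi$ and ends $\xi\pm\eta$ for an integer vector $\eta$. So $Q(B^1)=2\eta^2$. The coordinates of this vector sum to $2$, so it equals $2\unit_{t'}$ for some $t'$. Validity gives $s_t(B)=2-2\cdot\mathbf1[t'=t]\le0$. Hence
\[
Q(B^1)=Q(B^2)=2\unit_t\qquad\text{and}\qquad s_t(B)=0 .
\]
Validity now gives $r_t(B)\le0$, and the first assertion follows from Claim~\ref{claim:ranks}(b).

Write $\nu_i:=(\nu_{i,t})_t$. Let $b_i$ be the sum of $Q(B^1)=Q(B^2)$ over the regular outer members with a key of station $i$. Layer $1$ of station $i$ and layer $2$ of station $i+1$ both have total $Q$ equal to $0$. An item contributes at most $2$ in absolute value to each coordinate. Therefore
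\[
\|2\nu_i+b_i\|_\infty\le2E,\qquad\|2\nu_{i+1}+b_i\|_\infty\le2E,
\]
and so $\|\nu_i-\nu_1\|_\infty\le2IE$ for all $i$. Also $R-E\le\|\nu_1\|_1\le R$. Thus $\lambda:=\nu_1/\|\nu_1\|_1$ satisfies $|\nu_{i,t}-\lambda_tR|\le(2I+1)E=2^{O(h)}$.

Finally, $\sum_i\nu_{i,t}\le1.1d/h\le2.42IR/h$. So $\lambda_t$ exceeds $2.42/h$ by at most a negligible amount. Hence $\lambda_t\le3/h$, that is, $q\lambda_t\le1/2$.
\end{proof}

For a node $a$ of level $t$, let $z_a$ be the number of tree members of type $t$ whose model is one of the $q$ canonical bundles of $a$. For a leaf $p$, let $a(t,p)$ be the node of level $t$ that contains $p$.

\begin{claim}\label{claim:prices}
For every leaf $p$,
\[
\sum_{t=1}^h\bigl(q\lambda_t-z_{a(t,p)}\bigr)H_{a(t,p)}(p)\le3u+1 .
\]
\end{claim}
\begin{proof}
We put prices on the items and add them up in two ways. Define nonincreasing functions of positions and of cells by
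\[
\psi(x):=\min\{1,\max\{0,p-x/R\}\},\qquad
\varphi(p',\beta):=\begin{cases}
D/R&p'<p,\\
-\beta/R&p'=p,\\
-D/R&p'>p.
\end{cases}
\]
Let $(\omega_1,\omega_2,\omega_3):=(1,2,1)$. The price $\pi$ is defined on the three classes of the $j$-shift shape as follows.
\begin{itemize}
\item A follower at position $x$ (in $X_1$, $Y_2$ or $X_3$) has price $\omega_j\psi(x)$.
\item A token in cell $(p',\beta)$ has price $\omega_j\varphi(p',\beta)$.
\item A leader at position $x$ (in $Y_1$, $X_2$ or $Y_3$) has price $-\omega_j\bigl(\psi(x)+\varphi(\lceil x/R\rceil,0)\bigr)$.
\end{itemize}
All other items have price $0$. Every price is at most $3$ in absolute value, and token prices are $O(D/R)$.

\emph{Shift bundles.} Take a canonical shift bundle with a non-marginal leader at position $x$. Let $p'=\lceil x/R\rceil$ and $\beta=\beta_j(p')$. By~\eqref{eq:shift}, its price is
\[
\omega_j\bigl(\psi(x-\beta)-\psi(x)+\varphi(p',\beta)-\varphi(p',0)\bigr)=0 .
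\]
Indeed, the two differences are $\beta/R$ and $-\beta/R$ if $p'=p$, and both vanish otherwise. By Claim~\ref{claim:ranks}(a), a shift member with a non-marginal leader therefore has price at most $0$.

If the leader is marginal, a canonical shift bundle has price $O(D/R)$ in absolute value. A shift member has price at most $O(D/R)$, because its follower is at most $D$ positions before its leader. There are only $O(ND)$ marginal leaders. So the shift bundles of each canonical partition have negligible total price, and the total price of the shift members is bounded above by a negligible amount.

\emph{Tree bundles.} A canonical tree bundle of node $a$ has price $H_a(p)+O(D/R)$, and a padding bundle has price $O(D/R)$. A tree member has its leader no later, and its followers no earlier, than its model does. So its price exceeds that of its model by at most $O(D/R)$. There are at most $D+u$ tree members, since at least $NR-u$ items of $X_1$ share a member with an item of $Y_1$. Up to a negligible term, the tree members thus have total price at most $\sum_tz_{a(t,p)}H_{a(t,p)}(p)$.

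\emph{Inner bundles.} Let $\pi_{i,t}$ be the price of a token in cell $\theta_t(i)$. The canonical inner bundles of type $t$ have total price $\Theta_t:=R\sum_i\pi_{i,t}$. By Claim~\ref{claim:mixture}, the regular inner members have total price at most $\sum_{i,t}\nu_{i,t}\pi_{i,t}$, and this differs from $\sum_t\lambda_t\Theta_t$ by a negligible amount. There are at most $E$ other inner members, and their total price is negligible.

Outer bundles and fillers have price $0$. Summing over the canonical partition of type $t$ therefore gives, up to a negligible term,
\[
\pi(\items)=qH_{a(t,p)}(p)+\Theta_t .
\]
Summing over the members and the uncovered items gives, up to a negligible term,
\[
\pi(\items)\le\sum_tz_{a(t,p)}H_{a(t,p)}(p)+\sum_t\lambda_t\Theta_t+3u .
\]
Average the first relation over $t$ with weights $\lambda_t$, and compare it with the second.
\end{proof}

The numbers $\lambda_t$ and $z_a$ do not depend on $p$, so we may choose $p$ by walking down the tree. At a node $a$ of level $t$, go to the left half if $z_a=0$ and to the right half otherwise. In the first case, the $t$-th term in Claim~\ref{claim:prices} is $q\lambda_t$. In the second case it is
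\[
z_a-q\lambda_t\ge1/2\ge q\lambda_t .
\]
At the leaf we reach, the claim gives
\[
h/6=\sum_tq\lambda_t\le3u+1<3h/20+1,
\]
which is false for $h\ge60$. This proves part (ii) and completes the proof of Lemma~\ref{lem:cover}.\qed

\section{Conclusion}
The number of spare agents needed for an ordinal MMS guarantee for chores is at most $O(\log^2n)$, and in the worst case at least $\Omega(\log n)$. The lower bound holds for goods as well. For chores, it is the correct order whenever no chore is tiny compared with the share.

The main open question is whether $O(\log n)$ spare agents always suffice. The second logarithm in Lemma~\ref{lem:round} comes from keeping separate helpers for each scale of costs. In ordinary bin packing, Hoberg and Rothvoss~\cite{HR} avoid the corresponding loss by gluing small items into larger ones, but glued items have no common order when the agents' costs differ. It would also be interesting to find the smallest $n$ for which 1-out-of-$(n-1)$ MMS fails, and to decide whether a bounded number of distinct cost functions can force an unbounded loss.

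\begin{thebibliography}{99}\small
\bibitem{Aziz} H.~Aziz, G.~Rauchecker, G.~Schryen and T.~Walsh. Algorithms for max-min share fair allocation of indivisible chores. In \emph{AAAI}, 2017.
\bibitem{Behrend} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32, 1946.
\bibitem{Budish} E.~Budish. The combinatorial assignment problem: Approximate competitive equilibrium from equal incomes. \emph{J. Political Economy}, 119(6), 2011.
\bibitem{DoronArad} I.~Doron-Arad. Additive $\Omega(\log^*OPT)$ gap for bin packing with three items per bin. arXiv:2611.09447, 2026.
\bibitem{EPR} F.~Eisenbrand, D.~P\'alv\"olgyi and T.~Rothvo\ss. Bin packing via discrepancy of permutations. \emph{ACM Trans. Algorithms}, 9(3), 2013.
\bibitem{EGlower} T.~Ezra and T.~Garbuz. Improved impossibility bounds for maximin share allocations. arXiv:2609.15085, 2026.
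\bibitem{EG} T.~Ezra and T.~Garbuz. Preprint, arXiv:2609.33234, 2026.
\bibitem{FG} U.~Feige and V.~Grinberg. Approximate MMS allocations for large number of agents. arXiv:2611.33051, 2026. The ordinal bound is restated and reproved there from an earlier paper by the same authors.
\bibitem{FGlower} U.~Feige and V.~Grinberg. Asymptotic inapproximability bounds for MMS allocations. arXiv:2612.06238, 2026.
\bibitem{FST} U.~Feige, A.~Sapir and L.~Tauber. A tight negative example for MMS fair allocations. In \emph{WINE}, 2021.
\bibitem{GHS} J.~Garg, X.~Huang and E.~Segal-Halevi. Improved maximin share approximations for chores by bin packing. In \emph{AAAI}, 2025. arXiv:2411.04391.
\bibitem{HR} R.~Hoberg and T.~Rothvoss. A logarithmic additive integrality gap for bin packing. In \emph{SODA}, 2017.
\bibitem{HSS} H.~Hosseini, A.~Searns and E.~Segal-Halevi. Ordinal maximin share approximation for chores. In \emph{AAMAS}, 2022.
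\bibitem{HL} X.~Huang and P.~Lu. An algorithmic framework for approximating maximin share allocation of chores. In \emph{EC}, 2021.
\bibitem{HS} X.~Huang and E.~Segal-Halevi. A reduction from chores allocation to job scheduling. In \emph{EC}, 2023.
\bibitem{KK} N.~Karmarkar and R.~M. Karp. An efficient approximation scheme for the one-dimensional bin-packing problem. In \emph{FOCS}, 1982.
\bibitem{KT} J.~Katz and L.~Trevisan. On the efficiency of local decoding procedures for error-correcting codes. In \emph{STOC}, 2000.
\bibitem{Kunisky} D.~Kunisky. The discrepancy of unsatisfiable matrices and a lower bound for the Koml\'os conjecture constant. \emph{SIAM J. Discrete Math.}, 37(2), 2023.
\bibitem{KPW} D.~Kurokawa, A.~D. Procaccia and J.~Wang. Fair enough: Guaranteeing approximate maximin shares. \emph{J. ACM}, 65(2), 2018.
\bibitem{LST} J.~K. Lenstra, D.~B. Shmoys and \'E.~Tardos. Approximation algorithms for scheduling unrelated parallel machines. \emph{Math. Programming}, 46, 1990.
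\bibitem{LLTWZ} Z.~Lin, S.~Liu, B.~Tao, X.~Wu and Y.~Zhang. $(1-\varepsilon)$-MMS allocations. arXiv:2611.33052, 2026.
\bibitem{LWZ} Z.~Lin, X.~Wu and S.~Zhou. Best-of-many-worlds MMS allocation for chores with sublinear disposals. arXiv:2611.04884, 2026.
\bibitem{MaWu} S.~Ma and X.~Wu. MMS allocation for chores with item disposals. arXiv:2610.25320, 2026.
\bibitem{NNN} A.~Newman, O.~Neiman and A.~Nikolov. Beck's three permutations conjecture: A counterexample and some consequences. In \emph{FOCS}, 2012.
\bibitem{OpenAI} OpenAI. Additive hardness and unbounded configuration gaps in bin packing. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem{Zhang} Y.~Zhang. Exact MMS allocations under personalized bivalued valuations: Goods and chores. arXiv:2608.15822, 2026.
\end{thebibliography}

\end{document}
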